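\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\pf}{\medskip\noindent{\sl Proof}.\ }
\newcommand{\qed}{\ \ensuremath{\square}\medskip}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{The Resolution Limit for Reconstructing H\"older Conductivities from Generalized Polarization Tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}
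\maketitle

\begin{abstract}
This paper determines how accurately a planar conductivity of class $C^\alpha$, $0<\alpha\le1$, can be reconstructed from its generalized polarization tensors (GPTs). Suppose that the GPTs of order at most $N$ are known with error $\epsilon$, and let $L=\min(N,\log(1/\epsilon))$. We show that the worst-case error in the maximum norm is $L^{-\beta}$, up to a power of $\log L$, where
$$\beta=\min(\alpha,2\alpha^2).$$
No smallness of the conductivity is assumed. The same $\beta$ is the optimal exponent of logarithmic stability for Calder\'on's problem in the plane. For $\alpha\ge1/2$ it agrees with the exponent of the linearized problem. For $\alpha<1/2$ the nonlinear problem is strictly more unstable than its linearization, because unresolved oscillations displace resolved features. The upper bound rests on a quantitative form of the argument principle in the frequency variable. The lower bound is attained by radial conductivities whose first $N$ GPTs agree exactly.
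\end{abstract}

\noindent{\footnotesize{\bf Mathematics subject classification:} 35R30, 35J25, 30C62}

\section{Introduction}

An inclusion placed in an electric field creates a perturbation which can be expanded at infinity in multipoles. The coefficients of this expansion are the generalized polarization tensors (GPTs); see \cite{AK}. Ammari, Deng, Kang and Lee \cite{ADKL} defined them for inhomogeneous inclusions and proposed to solve the inverse conductivity problem by matching GPTs of increasing order. They studied the resolution of this method after linearization, and left the stability and resolution analysis of the full problem for future work.

To formulate the question, identify $\RR^2$ with $\CC$, let $B_r$ be the disk of radius $r$ centered at $0$, and put $B=B_1$. For $0<\alpha\le1$ and $K>0$, let $\Ccal=\Ccal(\alpha,K)$ be the set of conductivities $\sigma=e^{2\gamma}$ such that $\gamma$ is real, vanishes outside $B$, and satisfies
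$$|\gamma(x)-\gamma(y)|\le K|x-y|^\alpha,\qquad x,y\in\RR^2 .$$
Given a harmonic function $h$ in $\RR^2$, let $u_h$ solve
\be\label{cond}
\nabla\cdot\sigma\nabla u_h=0\quad\mbox{in }\RR^2,\qquad u_h(x)-h(x)=O(|x|^{-1})\quad\mbox{as }|x|\to\infty .
\ee
By \cite[Section 4]{ADKL}, the contracted GPTs are the values of the bilinear form
\be\label{gpt}
M(h,h')=\int_B(\sigma-1)\nabla u_h\cdot\nabla h'
\ee
on the real and imaginary parts of $z^n$ and $z^m$, $m,n\ge1$. We write $M_{mn}$ for any of these four numbers. The accuracy that can be achieved from the GPTs of order at most $N$, measured with error $\epsilon\ge0$, is
\be\label{defE}
\Ecal(N,\epsilon)=\sup\Big\{\|\sigma_1-\sigma_2\|_{L^\infty}:\ \sigma_1,\sigma_2\in\Ccal,\ \max_{m,n\le N}|M_{mn}(\sigma_1)-M_{mn}(\sigma_2)|\le\epsilon\Big\}.
\ee
After linearization at $\sigma=1$, these GPTs give the moments of $\gamma$ against all polynomials of degree less than $N$. Polynomial approximation then predicts that $\Ecal(N,0)$ is of order $N^{-\alpha}$.

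The full set of GPTs is equivalent to the Dirichlet-to-Neumann (DtN) map. In the plane it determines the conductivity, by the theorems of Nachman \cite{Na} and, for bounded measurable conductivities, Astala and P\"aiv\"arinta \cite{AP}. Logarithmic stability for H\"older conductivities was proved by Barcel\'o, Faraco and Ruiz \cite{BFR}, with an unspecified exponent. Clop, Faraco and Ruiz \cite{CFR} treated fractional Sobolev spaces, and Faraco and Prats \cite{FP} treated arbitrary integral moduli of continuity. In the estimate of \cite{FP} the modulus is composed with itself. For smoother conductivities, Santacesaria \cite{Sa} obtained exponents that grow with the smoothness. In the other direction, Mandache \cite{Ma} showed that a logarithm is unavoidable. His argument and its extensions \cite{KRS} count degrees of freedom, and give exponents proportional to the smoothness. To our knowledge, the optimal exponent was not known for any $\alpha\le1$. In three dimensions, uniqueness itself depends on regularity; see the recent preprints \cite{Liu,OAI}.

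The purpose of this paper is to find the optimal exponent. We prove that
\be\label{main}
c\,L^{-\beta}\le\Ecal(N,\epsilon)\le C\,L^{-\beta}\log^4L,\qquad \beta=\min(\alpha,2\alpha^2),\quad L=\min\Big(N,\log\frac1\epsilon\Big),
\ee
for all large $L$, with $c,C>0$ depending only on $\alpha$ and $K$ (Theorems \ref{th:upper} and \ref{th:lower}). The same exponent is optimal for the DtN map. Thus the linearized prediction is correct, up to logarithms, if and only if $\alpha\ge1/2$.

The loss for $\alpha<1/2$ is not explained by counting, since $O(N^2)$ point values describe any member of $\Ccal$ with accuracy $N^{-\alpha}$. Its origin is the following. Oscillations of wavelength $1/N$ and amplitude $N^{-\alpha}$ are not resolved, but they act as an anisotropy of size $N^{-2\alpha}$. This cannot be distinguished from a change of variables which moves points by $N^{-2\alpha}$. Such a displacement changes a $C^\alpha$ function by $N^{-2\alpha^2}$, and it exceeds the wavelength precisely when $\alpha<1/2$. The link between homogenization and instability is well known qualitatively \cite{KV,AC,FKR}. Here we show that it gives the exact rate.

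For the upper bound we use the exponentially growing solutions and the $\db$-equation of \cite{AP}, where the argument principle in the frequency variable also originates. Averaging over the frequency is borrowed from Haberman and Tataru \cite{HT}. When $\alpha<1/2$ we only control the phases of these solutions up to large errors, so a perturbation argument is not available. We show instead that the difference of the phases for two conductivities is almost holomorphic in the frequency. This turns averaged bounds into uniform ones. The lemma behind this is related in spirit to Globevnik's characterization of holomorphic extendibility by winding numbers \cite{Gl}. For the lower bound we use a GPT-vanishing coating. Such coatings were introduced in \cite{AKLL} for cloaking; see also \cite{SD}. Ours is designed to delay the response of the core.

The paper is organized as follows. In section 2 we relate the GPTs to exponentially growing solutions. Section 3 contains estimates for the phases of these solutions, and section 4 the holomorphic approximation lemma. We prove the upper bound in section 5 and the lower bound in section 6. Unless stated otherwise, constants depend only on $\alpha$ and $K$.

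\section{Contracted GPTs and exponentially growing solutions}

Let $\Tcal g(z)=\pi^{-1}\int g(y)(z-y)^{-1}dy$ be the Cauchy transform and let $\Scal=\p\Tcal$. Recall that $\|\Scal\|_{L^p\to L^p}\le Cp$ for $p\ge2$, and that this norm tends to $1$ as $p\to2$; see \cite{AIM}. A real-linear map $X$ of $\CC$ and its transpose $X^*$ will be written as
\be\label{transp}
Xa=X_+a+\overline{X_-a},\qquad X^*c=X_+c+X_-\bar c .
\ee
Thus $\re(c\,Xa)=\re((X^*c)\,a)$ and $(XY)^*=Y^*X^*$.

If $\nabla\cdot\sigma\nabla u=0$ and $v$ is the stream function, $\nabla v=\sigma(-\p_2u,\p_1u)$, then $f=u+iv$ satisfies
\be\label{belt}
\db f=\mu\,\overline{\p f},\qquad \mu=\frac{1-\sigma}{1+\sigma}.
\ee
We need the following results of \cite[Sections 4--6]{AP}, in which we have replaced $ik$ by $k$.

\begin{theorem}[Astala--P\"aiv\"arinta]\label{th:AP}
Let $\sigma\in\Ccal$. For $a,k\in\CC$, equation \eqref{belt} has a unique solution in $\CC$ with
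$$f_a(z,k)=e^{kz}\big(a+d(a,k)z^{-1}+O(z^{-2})\big)\quad\mbox{as }|z|\to\infty.$$
It is continuous in $(z,k)$, smooth in $k$, and equal to $a$ when $k=0$. The real-linear map $\Phi(z,k):a\mapsto f_a(z,k)$ is invertible. For all $z,c\in\CC$, the function $p(k)=\Phi(z,k)^*c$ satisfies
\be\label{dbar}
\p_{\bar k}p=\tau(k)\,\bar p,
\ee
where $\overline{\tau(k)}=\frac12(d(1,k)+i\,d(i,k))$ and $|\tau|\le1$.
\end{theorem}

In the notation of \cite{AP}, $f_1=f_\mu$ and $f_i=if_{-\mu}$, and the choices $c=1$ and $c=i$ give the functions $u_1$ and $u_2$ of that paper.

For $a\ne0$ write $f_a=ae^{kz+\psi}$ with $\psi\to0$ at infinity. Then $\psi=\Tcal\db\psi$ and $|\db\psi|\le|\mu|(|k|+|\Scal\db\psi|)$. Taking $p>2$ close to $2$, we get $\|\db\psi\|_{L^p}\le C|k|$, and hence
\be\label{crude}
|\psi|\le C|k| .
\ee

\begin{lemma}\label{le:tau}
Suppose that the GPTs of order at most $N$ of $\sigma_1,\sigma_2\in\Ccal$ differ by at most $\epsilon$. Then
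$$|\tau_1(k)-\tau_2(k)|\le Ce^{C|k|}(\epsilon+2^{-N}),\qquad k\in\CC .$$
\end{lemma}

\pf Let $M^j$ be the form \eqref{gpt} for $\sigma_j$. Let $u=u_h$ for $\sigma_1$ and $u'=u_{h'}$ for $\sigma_2$. Set
$$I(u,u')=\int_{|x|=r}(u'\p_\nu u-u\,\p_\nu u')\,ds,$$
which does not depend on $r>1$. Green's formula gives $I(h,h')=0$, $I(u,h')=M^1(h,h')$ and $I(h,u')=-M^2(h',h)$. Letting $r\to\infty$ gives $I(u-h,u'-h')=0$. When $\sigma_1=\sigma_2$ we have $I(u,u')=0$, so the forms are symmetric. Therefore
\be\label{aless}
(M^1-M^2)(h,h')=I(u,u')=\int_B(\sigma_1-\sigma_2)\nabla u\cdot\nabla u' .
\ee
The energy estimate $\|\nabla u_h\|_{L^2(B)}\le C\|\nabla h\|_{L^2(B)}$ shows that $|M_{mn}|\le C\sqrt{mn}$.

Let $|a|=|a'|=1$. Take $u=\re f$ and $u'=\re f'$, where $f=f^1_a(\cdot,k)$ and $f'=f^2_{a'}(\cdot,-k)$. Then $h$ and $h'$ are the real parts of the entire parts of the Laurent series of $f$ and $f'$. By the Cauchy--Riemann equations and the residue theorem,
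$$I(u,u')=\im\oint f'\,df=2\pi\re\big[k\,(a\,d_2(a',-k)+a'd_1(a,k))\big].$$
The right-hand side vanishes if $d_1$ is replaced by $d_2$. Subtracting, we find
$$2\pi\re\big[ka'(d_1(a,k)-d_2(a,k))\big]=(M^1-M^2)(h,h').$$
By \eqref{crude} and Cauchy's estimate on $|z|=4$, the coefficients of $z^n$, $n\ge1$, in $f$ and $f'$ are at most $C|k|e^{C|k|}4^{-n}$. So the right-hand side is at most $C|k|^2e^{C|k|}(\epsilon+2^{-N})$. Since $a$ and $a'$ are arbitrary, the lemma follows. \qed

We say that a continuous function on a closed disk \emph{has positive zeros} if it vanishes identically, or if all its zeros in the open disk are isolated and of positive index. The next lemma is classical \cite{Ve}.

\begin{lemma}\label{le:vekua}
Let $|\tau|\le1$ on $B_R$.
\begin{itemize}
\item[(i)] Every solution $p\in C(\overline{B_R})$ of \eqref{dbar} has positive zeros.
\item[(ii)] For $g\in L^\infty(B_R)$ there is $p\in C(\overline{B_R})$, depending real-linearly on $g$, such that $\db p=\tau\bar p+g$ and $|p|\le2Re^{4R}\|g\|_\infty$.
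\end{itemize}
\end{lemma}

\pf Extend $\tau$ and $g$ by zero. Given $p$, let $\omega=\Tcal(\tau\bar p/p)$, where the quotient is taken to be $0$ if $p=0$. Then $\omega$ is continuous and $|\omega|\le2R$. In case (i), $e^{-\omega}p$ is holomorphic. For (ii), consider the Fredholm equation $p=\Tcal(\tau\bar p+g)$ in $C(\overline{B_R})$. Any solution extends to $\CC$, tends to $0$ at infinity, and satisfies $e^{-\omega}p=\Tcal(e^{-\omega}g)$. This gives the bound, and with it uniqueness and existence. \qed

\section{Properties of the phases}

Let $X$ be a real-linear map with positive determinant, that is, $|X_-|<|X_+|$. A \emph{phase} of $X$ is a continuous function $\theta$ on $\CC\setminus\{0\}$ such that $Xa=ae^{\theta(a)}$. Phases add under composition and change sign under inversion, after the appropriate change of the argument $a$. Each determination of $\log X_+$ gives a phase of $X$ and a phase of $X^*$, namely
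$$\log X_++\Log\Big(1+\frac{\overline{X_-a}}{X_+a}\Big)\quad\mbox{and}\quad\log X_++\Log\Big(1+\frac{X_-\bar c}{X_+c}\Big),$$
where $\Log$ is the principal branch. \emph{These two functions have the same range.} Bounds for the phase of $X$ therefore pass to $X^*$.

For $t\in\RR$ let
$$D_ta=e^t\re a+ie^{-t}\im a=a\cosh t+\bar a\sinh t .$$
Fix $\sigma=e^{2\gamma}\in\Ccal$ and a point $z\in B$, and put
$$\Psi(w,k)=D_{\gamma(z)}\Phi(w,k).$$
There is a unique continuous function $\theta$, equal to $\Log(D_{\gamma(z)}a/a)$ when $k=0$, such that
$$\Psi(w,k)a=a\exp\big(kw+\theta(w,k;a)\big).$$
Define
$$T(\lambda)=(1+\lambda^{1-2\alpha})\log^3\lambda .$$

\begin{lemma}\label{le:phase}
There is $\lambda_0$ such that for $\lambda\ge\lambda_0$, $|k|\le\lambda$, $w\in\CC$ and $a\ne0$,
\begin{gather}
|\theta(w,k;a)|\le C\lambda^{1-\alpha},\label{ph1}\\
|\theta(w,k;a)-\theta(z,k;a)|\le C\lambda^{-\alpha}\log\lambda\;(1+\lambda|w-z|).\label{ph2}
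\end{gather}
Moreover,
\be\label{ph3}
\frac1{|B_\lambda|}\int_{B_\lambda}\sup_a|\theta(z,k;a)|^2\,dk\le CT(\lambda)^2 .
\ee
\end{lemma}

\pf Put $\eta=\lambda^{-\alpha}$. Let $\gamma_\lambda$ be a mollification of $\gamma$ at scale $1/\lambda$, and let $q=\db\gamma_\lambda$ and $\nu=\tanh(\gamma_\lambda-\gamma)$. Both $q$ and $\nu$ are supported in $B_2$, and
$$|q|\le C\eta\lambda,\qquad|\nu|\le C\eta .$$
Write $f_a=u+iv$ and $F=e^{\gamma_\lambda}u+ie^{-\gamma_\lambda}v$. Since $\db v=i\sigma\db u$, we have
$$\db F=q\bar F+(e^{\gamma_\lambda}-\sigma e^{-\gamma_\lambda})\db u,\qquad\overline{\p F}=qF+(e^{\gamma_\lambda}+\sigma e^{-\gamma_\lambda})\db u .$$
Hence $\db F=\nu\overline{\p F}+q(\bar F-\nu F)$. Write $F(w)=ae^{kw+\psi(w)}$ with $\psi\to0$ at infinity. Then
\be\label{psi}
\db\psi=(q+\nu\bar k)\frac{\bar F}F+\nu\frac{\bar F}F\,\overline{\p\psi}-q\nu,\qquad\psi=\Tcal\db\psi .
\ee
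The function $\psi$ is Lipschitz by Schauder theory. For $2\le p\le\log\lambda$ and large $\lambda$, we have $\|\nu\|_\infty\|\Scal\|_{L^p\to L^p}\le1/2$. Therefore
\be\label{Lp}
\|\nabla\psi\|_{L^p}\le Cp\,\eta\lambda .
\ee
With $p=4$ this gives $|\psi|\le C\eta\lambda$. With $p=\log\lambda$, Morrey's inequality gives
$$|\psi(w)-\psi(z)|\le C\eta\lambda\log\lambda\;|w-z|^{1-2/p}\le C\eta\log\lambda\;(1+\lambda|w-z|).$$
Since $\Psi(w,k)a=D_{\gamma(z)-\gamma_\lambda(w)}F(w)$, we also have
$$|\theta(w,k;a)-\psi(w)|\le C|\gamma(z)-\gamma_\lambda(w)|\le C\min\big(1,\eta(1+\lambda|w-z|)\big).$$
This proves \eqref{ph1} and \eqref{ph2}.

It remains to estimate $\psi(z)$ on average. By \eqref{Lp}, the last two terms in the expression for $\db\psi$ have $L^4$-norm at most $C\eta^2\lambda$, so they contribute at most $C\eta^2\lambda$ to $\psi(z)$. In the first term,
$$\bar F/F=(\bar a/a)\,e^{-i\xi_k\cdot y}e^{-2i\im\psi(y)},$$
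where $k\mapsto\xi_k$ is a linear similarity of ratio $2$. By a smooth dyadic partition of unity, write $(z-y)^{-1}=K_0+\sum_rK_r$ on $B_2$. Here $K_0$ is supported in $|y-z|\le2/\lambda$, the index $r$ runs through $O(\log\lambda)$ dyadic values in $[1/\lambda,8]$, and $K_r$ is supported in $|y-z|\le2r$ with $|K_r|\le C/r$ and $|\nabla K_r|\le C/r^2$. The part $K_0$ contributes at most $C\eta$.

Fix $r$, and put $\varphi=K_re^{-2i\im\psi}$ and $\Lambda=r^{-1}+\eta\lambda$. By \eqref{Lp} with $p=\log\lambda$ and H\"older's inequality,
$$\|\varphi\|_{L^2}+\Lambda^{-1}\|\nabla\varphi\|_{L^2}\le C\log\lambda,$$
uniformly in $a$ and $k$. Let $g$ be the restriction of $q$ or of $\lambda\nu$ to $|y-z|\le2r$. It does not depend on $a$ or $k$, and $\|g\|_{L^2}\le C\eta\lambda r$. Plancherel's theorem gives
$$\Big|\int g\,e^{-i\xi_k\cdot y}\varphi\,dy\Big|^2\le C\log^2\lambda\int\frac{|\hat g(\xi)|^2}{1+|\xi-\xi_k|^2/\Lambda^2}\,d\xi .$$
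The mean of the right-hand side over $k\in B_\lambda$ is at most
$$C(\Lambda/\lambda)^2\,\|g\|_{L^2}^2\log^3\lambda\le C(\eta+\eta^2\lambda)^2\log^3\lambda .$$
Summing over $r$ by Minkowski's inequality, we obtain \eqref{ph3}. \qed

\section{Positive zeros and holomorphic approximation}

A continuous function is holomorphic if its difference with every complex affine function has positive zeros. We need a version of this fact in which the affine functions are perturbed, and in which no modulus of continuity is assumed.

Let $H$ be continuous on $\overline B$ with $|H|\le1$. We say that $H$ is \emph{$\varepsilon$-positive} if there is a continuous function $G(c_0,c_1,\zeta)$ on $\CC^2\times\overline B$ such that
\be\label{epspos}
|G(c_0,c_1,\zeta)-c_0-c_1\zeta|\le\varepsilon(1+|c_0|+|c_1|),
\ee
and $H-G(c_0,c_1,\cdot)$ has positive zeros for all $c_0,c_1$. The constants in this section are absolute.

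\begin{lemma}\label{le:compact}
For every $\delta>0$ there is $\varepsilon_0>0$ with the following property. Let $H$ be as above, and let $G$ be continuous for $|c_0|,|c_1|\le7$ and $\zeta\in\overline B$. Suppose that $|G-c_0-c_1\zeta|\le\varepsilon_0$ and that each $H-G(c_0,c_1,\cdot)$ has positive zeros. Then there is a holomorphic function $g$ on $B_{1/2}$ with $|g|\le1$ and $|H-g|\le\delta$.
\end{lemma}

\pf Let $H_n,G_n$ satisfy the hypotheses with errors $\varepsilon_n\to0$. It suffices to show that a subsequence of $H_n$ converges uniformly on $B_{1/2}$ to a holomorphic function.

Fix $0<d<1/4$. We claim that for large $n$,
\be\label{lip}
|H_n(\zeta_1)-H_n(\zeta_2)|<6|\zeta_1-\zeta_2|\quad\mbox{if }\zeta_1,\zeta_2\in\overline{B_{1/2}},\ |\zeta_1-\zeta_2|\ge d .
\ee
The set of such pairs is connected, and the difference quotient has modulus at most $2$ at antipodal boundary points. If \eqref{lip} fails, there is thus a pair at which this modulus equals $6$. The affine function which interpolates $H_n$ at this pair has $|c_1|=6$ and $|c_0|\le4$.

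Use $y_j=c_0+c_1\zeta_j$, $j=1,2$, as coordinates for $(c_0,c_1)$. The map $(y_j)\mapsto(G_n(c_0,c_1,\zeta_j))$ is within $\varepsilon_n$ of the identity in each component. By Brouwer's theorem we can choose $(c_0,c_1)$ with $|y_j-H_n(\zeta_j)|\le\varepsilon_n$ and $G_n(c_0,c_1,\zeta_j)=H_n(\zeta_j)$ for $j=1,2$. This changes $c_0$ and $c_1$ by $O(\varepsilon_n/d)$. On $|\zeta|=1$ we have
$$|H_n-G_n+c_1(\zeta-\zeta_1)|\le2+2\varepsilon_n<|c_1(\zeta-\zeta_1)|,$$
so $H_n-G_n$ has winding number $1$. But it has two zeros of positive index. This contradiction proves \eqref{lip}.

For points at distance less than $d$, apply \eqref{lip} twice with a third point to get $|H_n(\zeta_1)-H_n(\zeta_2)|\le30d$. Since $d$ is arbitrary, a subsequence converges uniformly on $\overline{B_{1/2}}$ to a function $g$ with Lipschitz constant at most $6$. Suppose that $g$ is differentiable at $\zeta_0\in B_{1/2}$ and that $\db g(\zeta_0)\ne0$. Take $c_1=\p g(\zeta_0)$ and $c_0=g(\zeta_0)-c_1\zeta_0$. On a small circle around $\zeta_0$, the function $g-c_0-c_1\zeta$ has winding number $-1$. The same is then true of $H_n-G_n(c_0,c_1,\cdot)$ for large $n$, which is impossible. Hence $\db g=0$ almost everywhere, and $g$ is holomorphic. \qed

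An iteration of Campanato type now gives a rate.

\begin{lemma}\label{le:holo}
If $H$ is $\varepsilon$-positive, there is a holomorphic function $g$ on $B_{1/2}$ with $|H-g|\le C\varepsilon^{1/3}$.
\end{lemma}

\pf We may assume that $\varepsilon$ is small. Let $\vartheta=1/256$, so that $8\vartheta^2=\vartheta^{3/2}/2$, and let $\varepsilon_0$ correspond to $\delta=\vartheta^{3/2}/2$ in Lemma \ref{le:compact}. Put $t_j=\vartheta^j/2$ and $E_j=\vartheta^{3j/2}$. Fix $\zeta_0\in B_{1/2}$. Starting from $\ell_0=0$, we construct complex affine functions $\ell_j$ such that
$$|H-\ell_j|\le E_j\quad\mbox{on }|\zeta-\zeta_0|\le t_j,$$
and such that the coefficients of $\ell_{j+1}-\ell_j$ are $O(E_j/t_j)$. Since $\sum E_j/t_j<\infty$, the coefficients of $\ell_j$ stay bounded.

Given $\ell_j$, consider $\tilde H(\zeta)=(H-\ell_j)(\zeta_0+t_j\zeta)/E_j$, and transform the functions $G$ in the same way. The affine functions $c_0+c_1\zeta$ with $|c_0|,|c_1|\le7$ in the new variables come from affine functions with bounded coefficients in the old ones. So $\tilde H$ satisfies the hypotheses of Lemma \ref{le:compact} provided that $E_j\ge C_1\varepsilon$, with $C_1$ an absolute constant. The holomorphic function given by that lemma differs from its affine Taylor polynomial by at most $8\vartheta^2$ on $B_\vartheta$. Hence $\tilde H$ differs from this polynomial by at most $\vartheta^{3/2}$ there. Scaling back gives $\ell_{j+1}$.

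We stop at the first $j$ with $E_j<C_1\varepsilon$. Then $t=t_j$ is comparable to $\varepsilon^{2/3}$, and $H$ is within $C\varepsilon$ of a complex affine function on each disk of radius $t$ centered in $B_{1/2}$. Let $H_t$ be a radial mollification of $H$ at scale $t$. On $B_{1/2}$ we have $|H_t-H|\le C\varepsilon$ and $|\db H_t|\le C\varepsilon/t\le C\varepsilon^{1/3}$. The function $g=H_t-\Tcal(\chi_{B_{1/2}}\db H_t)$ has the required properties. \qed

\section{Stability analysis}

Throughout this section, $\sigma_j=e^{2\gamma_j}\in\Ccal$, $j=1,2$, have GPTs of order at most $N$ that differ by at most $\epsilon$, and $L=\min(N,\log(1/\epsilon))$ is large. We fix $z\in B$ and let $\Psi_j,\theta_j$ be as in section 3. All constants are independent of $z$.

\subsection{A common equation in the frequency variable}

Let $R=c_*L$, with $c_*>0$ small. For $|w|\le2$ and $c\in\CC$, the function $p=\Psi_1(w,\cdot)^*c$ satisfies
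$$\p_{\bar k}p=\tau_2\bar p+(\tau_1-\tau_2)\bar p .$$
Subtract from $p$ the function given by Lemma \ref{le:vekua}(ii) for $\tau=\tau_2$ and $g=(\tau_1-\tau_2)\bar p$. This defines real-linear maps $\tilde\Psi_1(w,k)$, continuous in $k\in\overline{B_R}$, such that $\tilde\Psi_1(w,\cdot)^*c$ solves \eqref{dbar} with $\tau=\tau_2$. By \eqref{crude}, $\|\Psi_1(w,k)^{\pm1}\|\le e^{CR}$. Hence Lemma \ref{le:tau} gives
\be\label{tilde}
\|\tilde\Psi_1\Psi_1^{-1}-I\|\le e^{CR}2^{-L}\le e^{-R}
\ee
if $c_*$ is small enough. So $\tilde\Psi_1$ has a phase $kw+\tilde\theta_1$, continuous in $k$, with $\tilde\theta_1=\theta_1+O(e^{-R})$. In particular, $\tilde\theta_1$ satisfies the estimates of Lemma \ref{le:phase} for $|w|\le2$ and $\lambda_0\le\lambda\le R$.

We call a function \emph{admissible} on $\overline{B_\lambda}$, $\lambda\le R$, if it has the form $(\Psi_2(z,k)^*)^{-1}p(k)$, where $p$ is a continuous solution of \eqref{dbar} with $\tau=\tau_2$. Admissible functions form a real vector space that is closed under uniform limits. They have positive zeros, by Lemma \ref{le:vekua}(i) and because $\Psi_2(z,k)^*$ is continuous in $k$ with positive determinant. Define
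$$P(w,k)=\tilde\Psi_1(w,k)\Psi_2(z,k)^{-1},\qquad Q(w,k)=\Psi_2(w,k)\Psi_2(z,k)^{-1}.$$
The functions $P(w,\cdot)^*c$ and $Q(w,\cdot)^*c$ are admissible. By \eqref{ph2} and the remark on transposes in section 3, for $c\ne0$, $w\in\CC$, $|k|\le\lambda$ and $\lambda\ge\lambda_0$,
\be\label{Q}
Q(w,k)^*c=c\,e^{k(w-z)+\phi(w,k;c)},\qquad|\phi|\le C\lambda^{-\alpha}\log\lambda\;(1+\lambda|w-z|),
\ee
with $\phi$ continuous. In the same way,
$$P(z,k)^*c=c\,e^{h(k;c)},$$
where $h$ is continuous and $h(k;\cdot)$ has the same range as $\tilde\theta_1(z,k;\cdot)-\theta_2(z,k;\cdot)$.

\subsection{Comparison of the phases}

Let
$$m(\lambda)=\max\Big(1,\ \sup_{|k|\le\lambda,\ c\ne0}|h(k;c)|\Big),\qquad\kappa=\min(1,2\alpha).$$
The next lemma says, in effect, that the two conductivities are displaced with respect to each other by at most $R^{-\kappa}$, up to logarithms.

\begin{lemma}\label{le:shift}
There is $\rho$ with $c\,R^\kappa/\log^3R\le\rho\le R$ such that $m(\rho)\le C$.
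\end{lemma}

\pf Let $\lambda\le R$ be large, write $m=m(\lambda)$, and fix $c\ne0$. Put $H(\zeta)=h(\lambda\zeta;c)/m$. For $c_0,c_1\in\CC$, let $s=mc_0$, $w=z+mc_1/\lambda$, and
$$G(c_0,c_1,\zeta)=c_0+c_1\zeta+m^{-1}\phi(w,\lambda\zeta;ce^s).$$
With $k=\lambda\zeta$, we have
$$c\,(e^{mH}-e^{mG})=P(z,k)^*c-Q(w,k)^*(ce^s),$$
which is admissible. If it vanishes identically, then $H-G$ is constant. Otherwise, each zero of $H-G$ is a zero of this admissible function, with the same index. In both cases $H-G$ has positive zeros. By \eqref{Q}, and since $m\ge1$, the function $H$ is $\varepsilon$-positive with $\varepsilon=C\lambda^{-\alpha}\log\lambda$. Lemma \ref{le:holo} gives a holomorphic function $g$ on $B_{\lambda/2}$ with
\be\label{hg}
|h(k;c)-g(k)|\le\lambda^{-\alpha/4}m(\lambda).
\ee
We use this in two ways.

First, $\sup_{B_{\lambda/4}}|g|$ is bounded by a constant times the quadratic mean of $g$ over $B_{\lambda/2}$. Together with \eqref{ph3} for both conductivities, this gives
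$$m(\lambda/4)\le C\lambda^{-\alpha/4}m(\lambda)+CT(\lambda).$$
By \eqref{ph1}, $m(R)\le CR$. Applying the last inequality $j=\lceil4/\alpha\rceil$ times, we obtain
\be\label{top}
m(R_1)\le CT(R),\qquad R_1=4^{-j}R .
\ee

Second, $|h(0;c)|\le C$ and $|g|\le2m(\lambda)$. Schwarz's lemma applied to $g-g(0)$ gives
\be\label{schwarz}
m(t\lambda)\le C(t+\lambda^{-\alpha/4})\,m(\lambda)+C,\qquad0<t<1/2 .
\ee
Let $\rho=R_1/T(R)$, which satisfies the stated bounds. Let $n=\lceil8/(\alpha\kappa)\rceil$ and $t=T(R)^{-1/n}$. For large $R$ we have $\rho\ge R^{\kappa/2}$ and $T(R)\le R$, so $\rho^{-\alpha/4}\le t$. Also $t\to0$ as $R\to\infty$. Applying \eqref{schwarz} $n$ times and using \eqref{top}, we conclude that
$$m(\rho)\le(Ct)^nm(R_1)+C\le C .\quad\square$$

\subsection{Comparison of the conductivities}

Bounded admissible functions are holomorphic up to a much smaller error than the one in Lemma \ref{le:holo}. This is because the holomorphic part can be subtracted without leaving the class.

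\begin{lemma}\label{le:linear}
Let $\rho\le R$ be large, and let $p$ be admissible on $\overline{B_\rho}$ with $|p|\le1$. Then there is a polynomial $g(k)$ such that
$$|p-g|\le C\rho^{-\alpha}\log\rho\quad\mbox{on }\overline{B_{\rho_*}},\qquad\rho_*=4^{-5}\rho .$$
\end{lemma}

\pf For large $\lambda$, $c\in\CC$ and $1\le n\le2\log\lambda$, define the admissible functions $S_{0,\lambda}[c]=c=Q(z,k)^*c$ and
$$S_{n,\lambda}[c](k)=\frac{n!}{2\pi n^n}\int_0^{2\pi}Q\Big(z+\frac{ne^{it}}\lambda,k\Big)^*(ce^{-int})\,dt .$$
If $\phi$ in \eqref{Q} were zero, this would equal $c(k/\lambda)^n$. For $|k|\le\lambda$ we have $|e^{k(w-z)}|\le e^n$ on the circle of integration, and $n!e^n/n^n\le e\sqrt n$. Therefore
\be\label{mono}
|S_{n,\lambda}[c](k)-c(k/\lambda)^n|\le C|c|(1+n)^2\lambda^{-\alpha}\log\lambda,\qquad|k|\le\lambda .
\ee

Let $p$ be admissible on $\overline{B_\lambda}$ with $|p|\le1$. Using $G=S_{0,\lambda}[c_0]+S_{1,\lambda}[c_1]$, we see that $p(\lambda\zeta)$ is $\varepsilon$-positive with $\varepsilon=C\lambda^{-\alpha}\log\lambda$. So $p$ is within $\lambda^{-\alpha/4}$ of a holomorphic function $\sum g_n(4k/\lambda)^n$ on $B_{\lambda/2}$, and $|g_n|\le2^{1-n}$. Set
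$$p'=\sum_{0\le n\le2\log(\lambda/4)}S_{n,\lambda/4}[g_n].$$
On $\overline{B_{\lambda/4}}$, the admissible function $p'$ is within $C\lambda^{-\alpha}\log\lambda$ of a polynomial, by \eqref{mono}. On the same disk,
$$|p-p'|\le\lambda^{-\alpha/4}+C\lambda^{-1}+C\lambda^{-\alpha}\log\lambda\le\lambda^{-\alpha/5}.$$
The remainder $p-p'$ is again admissible, so we may normalize it and repeat the argument on $\overline{B_{\lambda/4}}$. After five steps, starting from $\lambda=\rho$, the remainder is at most $C\rho^{-\alpha}$. \qed

\begin{theorem}\label{th:upper}
Let $0<\alpha\le1$, $K>0$ and $\beta=\min(\alpha,2\alpha^2)$. If $L=\min(N,\log(1/\epsilon))\ge2$, then
$$\Ecal(N,\epsilon)\le CL^{-\beta}\log^4L .$$
\end{theorem}

\pf We may assume that $L$ is large. Let $\rho$ be as in Lemma \ref{le:shift}, and put $\delta=\rho^{-\alpha}\log\rho$. Then $\|P(z,k)\|\le C$ for $|k|\le\rho$. For such $k$ and for $|w-z|\le1/\rho$, estimate \eqref{ph2} for $\tilde\theta_1$ gives
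$$P(w,k)=\tilde\Psi_1(w,k)\tilde\Psi_1(z,k)^{-1}P(z,k)=e^{k(w-z)}P(z,k)+O(\delta).$$
Let $b(k)=P(z,k)_-$, in the notation of \eqref{transp}. Since $2X_-=X^*1+iX^*i$, it follows that
$$\overline{e^{k(w-z)}}\,b(k)=\tfrac12\big(P(w,k)^*1+iP(w,k)^*i\big)+O(\delta).$$
By Lemma \ref{le:linear}, the left-hand side is within $C\delta$ of a polynomial in $k$ on $\overline{B_{\rho_*}}$.

Let $\langle\cdot\rangle$ denote the mean over the circle $|k|=\rho_*$. Taking $w=z$, we get $b(0)=\langle b\rangle+O(\delta)$. Taking $w=z+e^{it}/\rho$, we get
$$\Big\langle\frac k{\rho_*}\,\overline{\exp(ke^{it}/\rho)}\;b\Big\rangle=O(\delta),$$
because the mean of $k$ times a polynomial is zero. Multiply by $e^{it}$ and average over $t$. The mean of $e^{it}\,\overline{\exp(ke^{it}/\rho)}$ is $\bar k/\rho$, so $(\rho_*/\rho)\langle b\rangle=O(\delta)$. Thus $|b(0)|\le C\delta$.

On the other hand, $P(z,0)=D_{\gamma_1(z)-\gamma_2(z)}+O(e^{-R})$ by \eqref{tilde}. Hence
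$$b(0)=\sinh(\gamma_1(z)-\gamma_2(z))+O(e^{-R}).$$
We conclude that
$$|\gamma_1(z)-\gamma_2(z)|\le C\rho^{-\alpha}\log\rho\le CR^{-\alpha\kappa}\log^{1+3\alpha}R .$$
Since $\alpha\kappa=\beta$ and $R=c_*L$, the proof is complete. \qed

The theorem carries over to boundary measurements, with no assumption that the conductivities are known near the boundary.

\begin{corollary}\label{co:dtn}
Let $\Omega\subset\RR^2$ be a smooth bounded domain, and let $\|\log\sigma_j\|_{C^{0,\alpha}(\overline\Omega)}\le K$, $j=1,2$. Let $\Lambda_{\sigma_j}$ be the DtN maps, and suppose that $\|\Lambda_{\sigma_1}-\Lambda_{\sigma_2}\|_{H^{1/2}\to H^{-1/2}}\le\delta\le e^{-2}$. Then
$$\|\sigma_1-\sigma_2\|_{L^\infty(\Omega)}\le C\,|\log\delta|^{-\beta}\,(\log|\log\delta|)^4,$$
where $C$ depends only on $\alpha$, $K$ and $\Omega$.
\end{corollary}

\pf By scaling we may assume that $\overline\Omega\subset B_{1/2}$. The boundary stability theorem of Sylvester and Uhlmann \cite{SU} for continuous conductivities gives $\|\sigma_1-\sigma_2\|_{L^\infty(\p\Omega)}\le C\delta$. Extend $\gamma_j=\frac12\log\sigma_j$ to $x\notin\Omega$ by
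$$\gamma_j(x)=\chi(x)\min_{y\in\p\Omega}\big(\gamma_j(y)+K|x-y|^\alpha\big),$$
where $\chi\in C_0^\infty(B)$ equals $1$ on $B_{1/2}$. The extended conductivities lie in a fixed class $\Ccal(\alpha,K')$ and differ by at most $C\delta$ outside $\Omega$. The part of the integral in \eqref{aless} over $\Omega$ equals $\langle(\Lambda_{\sigma_1}-\Lambda_{\sigma_2})u,u'\rangle$. Hence the GPTs $M_{mn}$ differ by at most $C\delta\sqrt{mn}$. Now apply Theorem \ref{th:upper} with $N=\lceil|\log\delta|\rceil$ and $\epsilon=CN\delta$. \qed

\section{The resolution limit}

We now show that $\beta$ cannot be increased. We compare a core surrounded by an oscillating coating with a slightly deeper core that has no coating.

\subsection{Radial conductivities}

Let $\sigma=e^{2\gamma}$ be radial, and regard $\gamma$ as a function of the depth $s=-\log|x|$. Assume that $\gamma$ is Lipschitz in $s$ and vanishes for $s\le1$. For $n\ge1$ put $\lambda=2n$. Let $U(s)\cos n\theta$ be the solution of \eqref{cond} with $h=\re z^n$, and set $V=-\sigma U'/n$. Then $U'=-nV/\sigma$ and $V'=-n\sigma U$. The functions $y_\pm=e^\gamma U\pm e^{-\gamma}V$ satisfy
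\be\label{dirac}
y_+'=-\tfrac\lambda2y_++\gamma'y_-,\qquad y_-'=\tfrac\lambda2y_-+\gamma'y_+ .
\ee
Since $UV=n\int_s^\infty(\sigma U^2+V^2/\sigma)>0$, the ratio $W=y_-/y_+$ satisfies $|W|<1$. It solves $W'=\lambda W+\gamma'(1-W^2)$, and so
\be\label{ricc}
W(s)=-\int_s^\infty e^{-\lambda(t-s)}\gamma'(t)\,(1-W(t)^2)\,dt .
\ee
Outside $B$ we have $U=|x|^n+W(0)|x|^{-n}$, and $W(0)=e^{-\lambda}W(1)$. The GPT matrix is diagonal. Its entries, and the eigenvalues of the DtN map on $\p B$, are respectively
\be\label{radial}
-2\pi nW(0)\qquad\mbox{and}\qquad n\,\frac{1-W(0)}{1+W(0)} .
\ee
We call $1\le s\le2$ the coating and $s\ge2$ the core. If $\gamma=0$ in the coating, then $W(1)=e^{-\lambda}W(2)$.

\subsection{A coating that delays the response}

Fix $0<\delta\le1/4$, to be chosen in terms of $K$. In the rest of this section $\omega$ is a large parameter, and constants may depend on $\delta$ unless they are called absolute.

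\begin{lemma}\label{le:coat}
For large $\omega$ there is a Lipschitz function $\gamma_c$, supported in $[1,2]$, with the following properties.
\begin{itemize}
\item[(i)] Its $C^\alpha$-seminorm is at most $2\delta$. Moreover $\|\gamma_c\|_\infty\ge c\,\omega^{-\alpha}$, and the number $r=\int(\cosh2\gamma_c-1)\,ds$ is comparable to $\omega^{-2\alpha}$.
\item[(ii)] There is a holomorphic function $E$ on $|\lambda|\le2\omega$, real on the real axis, with $|E|\le1$ on the imaginary axis and $|\log E(\lambda)|\le Cr|\lambda|^2/\omega$. If $\gamma=\gamma_c$ in the coating, then for every core,
\be\label{delay}
W(1)=e^{-(1+r)\lambda}E(\lambda)\,W(2)+O(e^{-\omega}),\qquad0<\lambda\le\omega .
\ee
\end{itemize}
\end{lemma}

Thus, at low orders, the coating behaves like a homogeneous layer of thickness $1+r$.

\pf For a profile $\gamma$ on $[1,2]$ that vanishes at both ends and satisfies $|\gamma|\le1/4$, consider \eqref{dirac} with complex $\lambda$. The system is invariant under the exchange $y_+\leftrightarrow y_-$, $\lambda\to-\lambda$. So its transfer matrix from $s=2$ to $s=1$ has the form
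$$\begin{pmatrix}e^{\lambda/2}a(\lambda)&b(-\lambda)\\ b(\lambda)&e^{-\lambda/2}a(-\lambda)\end{pmatrix},\qquad a(\lambda)a(-\lambda)-b(\lambda)b(-\lambda)=1,$$
with $a$ and $b$ entire and real on the real axis. Replacing $\gamma$ by $-\gamma$ changes the sign of $b$. The equations for $(U,V)$ show that $a$ and $b$ depend continuously on $\gamma$ in the maximum norm, and that
$$|b(\lambda)|\le Ce^{|\lambda|},\qquad a(0)=1,\qquad a'(0)=\frac12\int(\cosh2\gamma-1)\,ds .$$
For $\re\lambda\ge0$ we have $-(|y_+|^2-|y_-|^2)'=\re\lambda\,(|y_+|^2+|y_-|^2)$. It follows that $|a(\lambda)|\ge1$ there.

We choose the profile as in the Hobby--Rice theorem \cite{HR}. Let $J=\lceil C_1\omega\rceil$, with $C_1$ a large absolute constant. Given $x$ in the unit sphere of $\RR^{J+1}$, divide $[1,2]$ into consecutive intervals $I_j$ of lengths $x_j^2$, and set
$$\gamma(s)=\delta J^{1-\alpha}\operatorname{sign}(x_j)\min\big(\operatorname{dist}(s,\p I_j),1/J\big),\qquad s\in I_j .$$
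We have $|\gamma|\le\delta J^{-\alpha}$ and $|\gamma'|\le\delta J^{1-\alpha}$. Also $|\gamma|\ge\delta J^{-\alpha}/8$ on a set of measure at least $1/2$. So (i) holds for every $x$. The first $J$ Taylor coefficients of $b$ at $0$ are odd continuous real functions of $x$. By the Borsuk--Ulam theorem they all vanish for some $x$, and we let $\gamma_c$ be the corresponding profile. Schwarz's lemma on $|\lambda|\le8\omega$ gives
$$|b(\lambda)|\le C2^{-J}e^{8\omega}\le e^{-\omega},\qquad|\lambda|\le4\omega .$$

On this disk $a(\lambda)a(-\lambda)=1+O(e^{-2\omega})$. Hence $f=\log a$ is holomorphic there, with $f(0)=0$, and its even part is $O(e^{-2\omega})$. Its odd part $f_o=\sum_{j\ \rm odd}f_j\lambda^j$ has real coefficients, with $f_1=r/2$, and $\re f_o\ge-Ce^{-2\omega}$ for $\re\lambda\ge0$. We now use Rogosinski's argument for typically real functions. For odd $j$,
$$f_j(4\omega)^j=\frac2\pi\int_{-\pi/2}^{\pi/2}\re f_o(4\omega e^{it})\cos jt\,dt,$$
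and $|\cos jt|\le j\cos t$ on this interval. Therefore
$$|f_j|(4\omega)^j\le j\,(4\omega f_1+Ce^{-2\omega})\le Cjr\omega .$$
It follows that $|f(\lambda)-r\lambda/2|\le Cr|\lambda|^2/\omega$ for $|\lambda|\le2\omega$. So $E=e^{r\lambda}a^{-2}$ has the stated bounds.

Finally, let $\lambda>0$ and $\tilde a=e^{\lambda/2}a(\lambda)$, so that $|\tilde a|\ge1$. The transfer matrix has determinant $1$, and hence
$$W(1)=\frac{b(\lambda)}{\tilde a}+\frac{W(2)}{\tilde a\,(\tilde a+b(-\lambda)W(2))}.$$
This gives \eqref{delay}. \qed

\subsection{Cores with a prescribed response}

For real functions on $(0,\infty)$, let
$$\|A\|=\|e^sA\|_{L^1}+r\|e^sA\|_{L^\infty},\qquad\hat A(\lambda)=\int_0^\infty e^{-\lambda s}A(s)\,ds .$$
The function $A$ in the next lemma is an analogue of Simon's $A$-amplitude \cite{Si}; see also \cite{Sy,DMMN} for radial conductivities.

\begin{lemma}\label{le:core}
If $\|A\|$ is smaller than an absolute constant, there is $q$ with $\|q-A\|\le C\|A\|^3$, $C$ absolute, such that the core $\gamma(2+s)=-\int_0^sq$ satisfies $W(2)=\hat A(\lambda)$ for all $\lambda>0$.
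\end{lemma}

\pf When $\|q\|_{L^1}$ is small, \eqref{ricc} is a contraction on $\{|W|\le1\}$ in the core, and its solution is given by a power series in $q$. The linear term of $W(2)$ is $\hat q(\lambda)$. The term of odd degree $j\ge3$ is a sum of at most $4^j$ integrals, one for each binary tree with $j$ vertices. Each has the form
$$\pm\int_\Sigma q(s_1)\cdots q(s_j)\,e^{-\lambda\ell}\,ds_1\cdots ds_j,$$
where $\Sigma\subset(0,\infty)^j$ does not depend on $\lambda$, and $\ell=\sum\pm s_i$ is nonnegative on $\Sigma$. This follows by induction: the corresponding exponent at the point $s$ is $\ell-s\ge0$, and the quadratic term in \eqref{ricc} replaces two forms $\ell',\ell''$ by $\ell'+\ell''-t$.

Consequently $W(2)$ is the Laplace transform of $q+\sum_{j\ge3}\mathcal{N}_j(q,\dots,q)$, where $\mathcal{N}_j$ is the $j$-linear map obtained by pushing these integrands forward under $\ell$. Since $e^\ell\le\prod e^{s_i}$, Young's inequality gives
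$$\|\mathcal{N}_j(q_1,\dots,q_j)\|\le4^j\prod\|q_i\| .$$
The contraction principle now solves $q+\sum\mathcal{N}_j(q,\dots,q)=A$ with the stated bound. \qed

In the variable $x$, such a core has oscillation at most $\|q\|$ and Lipschitz constant at most $C\|q\|/r$, including at the origin. So its $C^\alpha$-seminorm satisfies
\be\label{corenorm}
[\gamma]_{C^\alpha}\le C\|q\|\,r^{-\alpha},
\ee
with $C$ absolute.

Fix $\varphi\in C_0^\infty(0,1)$ with $\varphi\ge0$ and $\int\varphi=1$, and let
$$A_0(s)=\delta r^{\alpha-1}\varphi\big((s-1)/r\big).$$
It corresponds to a transition of height about $\delta r^\alpha$ and width $r$. The next lemma shows that the factor $E$ in \eqref{delay} can be absorbed by a negligible change of this transition. This is where $\alpha<1/2$ is used.

\begin{lemma}\label{le:filter}
Let $\alpha<1/2$. There are real functions $A_1,A_2$, supported in $[0,4]$, such that as $\omega\to\infty$,
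\begin{gather}
\|A_1-A_0\|+\|A_2-A_0(\cdot-r)\|=o(r^\alpha),\label{close}\\
|\hat A_2(\lambda)-e^{-r\lambda}E(\lambda)\hat A_1(\lambda)|\le e^{-\omega/40},\qquad0<\lambda\le\omega .\label{match}
\end{gather}
\end{lemma}

\pf Let $J=\lfloor\omega/16\rfloor$, and let $E_l$ be the Taylor polynomial of $E$ of degree $l$. Since $|E|\le e^{Cr\omega}$ on $|\lambda|\le2\omega$, and $r\to0$, Cauchy's estimates give
\be\label{taylor}
\begin{array}{ll}
|E_J-E|\le e^{Cr\omega}2^{-J}\le e^{-\omega/40}&\mbox{for }|\lambda|\le\omega,\\[2pt]
|E_J|\le2e^{Cr\omega}(|\lambda|/\omega)^J&\mbox{for }|\lambda|\ge\omega .
\end{array}
\ee
We remove high frequencies with a variant of the maximally flat filter \cite{He}. Let
$$\pi_0(\lambda)=\Big(\frac{\sinh(4\lambda/\omega)}{4\lambda/\omega}\Big)^2,\qquad\hat\chi=\sum_{j=J}^{2J}\binom{2J}j\pi_0^{\,j}(1-\pi_0)^{2J-j}.$$
The function $\pi_0$ is the two-sided Laplace transform of a probability density on $[-8/\omega,8/\omega]$. So $\hat\chi$ is the transform of an integrable function $\chi$ supported in $[-1,1]$. On the imaginary axis $\lambda=i\xi$ we have $0\le\pi_0\le1$, and therefore
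$$0\le\hat\chi\le\min\big(1,(4\pi_0)^J\big),\qquad1-\hat\chi\le(4(1-\pi_0))^J .$$
In particular, $1-\hat\chi\le3^{-J}$ for $|\xi|\le\omega/8$, and $\hat\chi\le(\omega/(2|\xi|))^{2J}$ for $|\xi|\ge\omega$. With \eqref{taylor} and $|E(i\xi)|\le1$, this gives $|E_J\hat\chi|\le2$ on the whole imaginary axis. Define
$$A_1=\chi*A_0,\qquad A_2(s)=\big(E_J(\p_s)A_1\big)(s-r).$$
These functions are smooth and supported in $[0,4]$.

Put $\Lambda=(\omega/r)^{1/2}$. Since $\alpha<1/2$, the number $r\Lambda=(r\omega)^{1/2}$ is at least a positive power of $\omega$. In particular $\Lambda\le\omega/8$. The function $E$ is bounded on $|\lambda|\le\Lambda$, so its $j$-th Taylor coefficient is at most $C\Lambda^{-j}$. Fix $l$, depending only on $\alpha$, such that $(r\Lambda)^{-l-1}=o(r)$. Considering $|\xi|\le\Lambda/2$ and $|\xi|\ge\Lambda/2$ separately, we find that on the imaginary axis
$$|E_J\hat\chi-E_l|+|\hat\chi-1|\le C(|\xi|/\Lambda)^{l+1}+Ce^{-\omega/40}.$$
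Moreover $|\hat A_0(i\xi)|\le Cr^\alpha(1+r|\xi|)^{-l-3}$. Fourier inversion yields
$$\|E_J(\p_s)A_1-E_l(\p_s)A_0\|_{L^\infty}+\|A_1-A_0\|_{L^\infty}\le Cr^{\alpha-1}\big((r\Lambda)^{-l-1}+e^{-\omega/40}\big)=o(r^\alpha).$$
Since all supports lie in $[0,4]$, the same holds in the norm $\|\cdot\|$. By scaling,
$$\|E_l(\p_s)A_0-A_0\|\le Cr^\alpha/(r\Lambda)=o(r^\alpha).$$
This proves \eqref{close}. Finally, $\hat A_2=e^{-r\lambda}E_J\hat A_1$ and $|\hat A_1(\lambda)|\le1$ for $\lambda>0$, so \eqref{match} follows from \eqref{taylor}. \qed

\subsection{Indistinguishable conductivities}

We can now prove the lower bound.

\begin{theorem}\label{th:lower}
Let $0<\alpha\le1$, $K>0$ and $\beta=\min(\alpha,2\alpha^2)$. For every large $N$ there are radial conductivities $\sigma_1,\sigma_2\in\Ccal(\alpha,K)$, equal to $1$ near $\p B$, such that
\begin{itemize}
\item[(i)] their GPTs of order at most $N$ coincide;
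\item[(ii)] all their GPTs differ by at most $e^{-cN}$, and $\|\Lambda_{\sigma_1}-\Lambda_{\sigma_2}\|_{H^{1/2}(\p B)\to H^{-1/2}(\p B)}\le e^{-cN}$;
\item[(iii)] $\|\sigma_1-\sigma_2\|_{L^\infty}\ge cN^{-\beta}$.
\end{itemize}
Consequently $\Ecal(N,\epsilon)\ge cL^{-\beta}$ for large $L$, and the exponent $\beta$ in Corollary \ref{co:dtn} cannot be increased.
\end{theorem}

\pf Let $\omega=C_2N$, with $C_2$ a large constant. If $\alpha<1/2$, take $A_1,A_2$ from Lemma \ref{le:filter}. If $\alpha\ge1/2$, take $A_1=A_2=0$, so that \eqref{match} holds trivially. Let $\sigma_1$ consist of the coating $\gamma_c$ and the core given by Lemma \ref{le:core} for $A_1$. Denote its ratio $W$ by $W_1(s;\lambda)$. By \eqref{delay} and \eqref{match},
\be\label{resid}
W_1(1;\lambda)=e^{-\lambda}\big(\hat A_2(\lambda)+O(e^{-\omega/40})\big)+O(e^{-\omega}),\qquad0<\lambda\le\omega .
\ee
So the numbers $d_n=e^{2n}W_1(1;2n)-\hat A_2(2n)$, $1\le n\le N$, are $O(e^{-\omega/40})$.

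The coefficients of a polynomial of degree $N$ are bounded by $e^{CN}$ times its $L^2$-norm on $[e^{-2},1]$, with $C$ absolute. Hence the Gram matrix of the functions $e^{-2ns}$, $1\le n\le N$, on $[0,1]$ has an inverse of norm at most $e^{CN}$. We can thus find $A_3$, supported in $[0,1]$, with
$$\hat A_3(2n)=d_n\quad(1\le n\le N),\qquad\|A_3\|_{L^\infty}\le e^{CN}\max|d_n|\le e^{-\omega/50},$$
provided that $C_2$ is large. Let $\sigma_2$ equal $1$ in the coating and have the core given by Lemma \ref{le:core} for $A_2+A_3$. Then
$$W_2(1;\lambda)=e^{-\lambda}(\hat A_2+\hat A_3)(\lambda).$$

Both amplitudes have norm at most $C\delta r^\alpha$ for large $N$, with $C$ absolute. By \eqref{corenorm} and Lemma \ref{le:coat}(i), $\sigma_1,\sigma_2\in\Ccal(\alpha,K)$ if $\delta$ is small.

By construction $W_1(0;2n)=W_2(0;2n)$ for $n\le N$, which is (i). For $2n\le\omega$ we use \eqref{resid}, and for $2n>\omega$ we use $|W_j(0;2n)|\le e^{-2n}$. In both cases
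$$|W_1(0;2n)-W_2(0;2n)|\le Ce^{-n}e^{-\omega/50}.$$
In view of \eqref{radial}, this gives (ii).

If $\alpha\ge1/2$, then $\gamma_1-\gamma_2=\gamma_c$ in the coating, and (iii) follows from Lemma \ref{le:coat}(i). If $\alpha<1/2$, we compare the two cores at depth $3+r$. The function $A_0$ is supported in $(1,1+r)$, and $A_0(\cdot-r)$ is supported in $(1+r,1+2r)$. So \eqref{close} and Lemma \ref{le:core} give
$$\gamma_1(3+r)=-\delta r^\alpha+o(r^\alpha),\qquad\gamma_2(3+r)=o(r^\alpha).$$
Since $r$ is comparable to $N^{-2\alpha}$, we obtain (iii).

For the bound on $\Ecal(N,\epsilon)$, use the above pair with $N$ replaced by $\lceil C_3L\rceil$, where $C_3\ge1$ is large. This pair is admitted in \eqref{defE}: by (i) if $L=N$, and by (ii) if $L=\log(1/\epsilon)$. The last assertion follows from (ii) and (iii). \qed

\section{Conclusion}

We have determined the rate at which GPTs resolve a H\"older conductivity in the plane. Any member of $\Ccal$ that fits the measured GPTs of order at most $N$ to within the noise level recovers the conductivity with error $O(L^{-\beta}\log^4L)$. No method has a worst-case error of smaller order than $L^{-\beta}$, even for radial conductivities. The exponent $\beta=\min(\alpha,2\alpha^2)$ is also the optimal exponent of logarithmic stability for the DtN map. It shows that a linearized resolution analysis is reliable for $\alpha\ge1/2$ and too optimistic for $\alpha<1/2$.

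Our upper and lower bounds differ by the factor $\log^4L$, and we do not know whether it can be removed. The upper bound uses both the dimension and the fact that the conductivity is real. It would be interesting to find the optimal exponent in three dimensions and for complex admittivities.

\end{document}
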